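\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Bun}{Bun}
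\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Zero-cycles over global function fields]{Zero-cycles over global function fields and the Lefschetz standard conjecture over $\C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Lefschetz standard conjecture for complex varieties, a special case of the Hodge conjecture, implies the Bloch--Beilinson conjecture for zero-cycles over all global function fields: the Albanese kernel of every smooth projective variety is torsion. For surfaces it follows that the Albanese kernel is finite and that $CH_0$ is finitely generated. Under the same hypothesis we prove that all Chow motives over finite fields are finite-dimensional, that Parshin's conjecture holds for surfaces, and that the Bass--Tate conjecture holds in positive characteristic. No conjecture in characteristic $p$ is assumed. The rational equivalences come from Hecke modifications of vector bundles on the projective line, by way of L.~Lafforgue's theorem.
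\end{abstract}

\maketitle

\section{Introduction}

For a smooth projective geometrically integral variety $X$ over a field $K$, write $A_0(X)\subset CH_0(X)$ for the classes of degree zero and
\[T(X)=\ker\big(A_0(X)\to\Alb_X(K)\big)\]
for the Albanese kernel. Over $\C$ this group is very large as soon as $X$ carries a nonzero $2$-form. Over a global field the opposite is expected.

\begin{conj}[Bloch, Beilinson; see \cite{Bei}]\label{BB}
If $K$ is a global field, then $T(X)$ is a torsion group.
\end{conj}

One also expects $CH_0(X)$ to be finitely generated, which would make $T(X)$ finite. Gazaki and Leal \cite{GL}, following Raskind and Spiess \cite{RS}, prove a $p$-adic counterpart of this finiteness for a large class of products of elliptic curves. The global statement enters their last section as a hypothesis.

This paper concerns the function field case. There Conjecture \ref{BB} follows from Beilinson's conjecture that rational and numerical equivalence agree over finite fields, up to torsion. The classical approach is Soul\'e's \cite{So}: one needs a polynomial equation for Frobenius modulo \emph{rational} equivalence. Such an equation exists for motives that are finite-dimensional in the sense of Kimura and O'Sullivan \cite{Ki,AK}. Kahn \cite{Ka} used this for varieties of abelian type over a finite field, but the total space of a nonconstant family is in general not known to be of that type. In Geisser's work \cite{Ge}, Beilinson's conjecture is assumed together with Tate's.

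We show that Conjecture \ref{BB} for function fields follows from a hypothesis which mentions neither rational equivalence nor characteristic $p$.

\begin{ass}\label{B}
The Lefschetz standard conjecture holds over $\C$: for every smooth projective complex variety, the inverses of the hard Lefschetz isomorphisms are induced by algebraic correspondences.
\end{ass}

This is a consequence of the Hodge conjecture.

\begin{thm}\label{main1}
Suppose that Assumption \ref{B} holds. Let $K$ be a global function field of any characteristic and $X$ a smooth projective geometrically integral variety over $K$. Then $T(X)$ is torsion. If $X$ is a surface, then $CH_0(X)$ is finitely generated and $T(X)$ is finite.
\end{thm}

\begin{exmp}
Under Assumption \ref{B}, the Somekawa group $K(K;E_1,E_2)\simeq T(E_1\times E_2)$ is finite for all elliptic curves $E_1,E_2$ over a global function field. There is no condition on their reduction.
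\end{exmp}

\subsection{Motives over finite fields}
Theorem \ref{main1} is deduced from the following result.

\begin{thm}\label{main2}
Suppose that Assumption \ref{B} holds, and let $Y$ be a smooth projective variety over a finite field.
\begin{enumerate}
\item The Chow motive of $Y$ is finite-dimensional.
\item Rational and numerical equivalence agree for one-cycles on $Y$ with rational coefficients.
\end{enumerate}
\end{thm}

A precedent for passing from $\C$ to finite fields is Milne's theorem \cite{Mi} that the Hodge conjecture for CM abelian varieties implies the Tate conjecture for abelian varieties over finite fields. In our case $Y$ is arbitrary and need not lift to characteristic zero.

\subsection{A corollary in $K$-theory}

\begin{cor}\label{Kcor}
Suppose that Assumption \ref{B} holds.
\begin{enumerate}
\item \textup{(Parshin's conjecture for surfaces.)} If $Y$ is a smooth projective surface over a finite field, then $K_i(Y)$ is torsion for all $i>0$.
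\item \textup{(The Bass--Tate conjecture.)} If $L$ has transcendence degree $m$ over $\F_p$, then $K_j^M(L)$ is torsion for all $j>m$.
\end{enumerate}
\end{cor}

All of these results are conditional on Assumption \ref{B}. We prove nothing about Conjecture \ref{BB} over number fields, and in dimension at least three we obtain torsion but not finiteness.

\subsection{Outline of the method}
For a smooth variety $V$ of pure dimension $m$, put
\[\delta_n(V)=\sum_{w\in S_n}\operatorname{sgn}(w)^{m+1}[\Gamma_w]\in CH^{mn}(V^n\times V^n)_\Q,\]
where $\Gamma_w$ is the graph of the permutation $w$. The central step is the following.

\begin{thm}\label{affine}
Suppose that Assumption \ref{B} holds. If $V$ is smooth, affine and equidimensional over any field, then $\delta_n(V)=0$ for some $n\geq1$.
\end{thm}

Smooth affine varieties lift, so it is enough to treat characteristic zero. Lefschetz pencils reduce the problem to the cohomology of a finite-dimensional motive $\cF$ on an open subset $U$ of $\PP^1$, twisted by a quadratic character $\chi$. The $d$-th symmetric power of this cohomology is the cohomology of a motive $\cF^{(d)}\otimes\chi$ on $\Sym^dU$, and we must show that it vanishes.

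\subsection*{Hecke modifications}
An elementary computation shows that, for large $d$, motives on $\Sym^dU$ obtained from Hecke modifications have no $\chi$-twisted cohomology. Lafforgue's theorem shows that the \emph{realization} of $\cF^{(d)}$ is a retract of the realization of such a motive. Assumption \ref{B} makes the retraction algebraic. Since the stalks of $\cF^{(d)}$ are finite-dimensional, it is then a retraction of motives.

\subsection*{Sources}
Symmetric powers and averaging operators come from the work of Deligne, Drinfeld, Laumon \cite{Lau} and Frenkel--Gaitsgory--Vilonen \cite{FGV} on the geometric Langlands correspondence. Our use of Lafforgue's theorem is modeled on the appendix of \cite{FGV}. Lemma \ref{vanish} is a geometric form of the fact that a Godement--Jacquet $L$-function twisted by a ramified character is a polynomial. Assumption \ref{B} is used in the spirit of Andr\'e's deformation principle \cite{An}. Nearby cycles were brought to bear on finite-dimensionality by Ayoub \cite{Ay3}, and relative motives of affine pairs are used for a related purpose by Bondarko \cite{Bo2}. Both of these works assume conservativity conjectures. The last step combines Soul\'e's argument with Deligne's gcd theorem, as used by Katz and Messing \cite{KM}.

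\subsection*{Notation}
The letter $\Omega$ denotes an algebraically closed field of characteristic zero and finite transcendence degree, which we enlarge when convenient. The prime $\ell$ is always invertible on the base. Sheaves have coefficients in $\overline\Q_\ell$, and we identify this field with $\C$. We write $U^{(d)}=\Sym^dU$.

\section{Motives and finite-dimensionality}

\subsection{Relative motives}
For $Y$ separated and of finite type over a field, let $\DM(Y)$ be the category of constructible motives with rational coefficients \cite{CD}. It has the six operations, and the $\ell$-adic realization $\rho$ commutes with them \cite{Ay2}. A motive which vanishes at all geometric points is zero. We write $R\Gamma$, $R\Gamma_c$ for the direct images to the base field, and $h(Y)=R\Gamma(Y,\one)$, $h_c(Y)=R\Gamma_c(Y,\one)$. If $Y$ is smooth of pure dimension $m$, then
\begin{equation}\label{hom}
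\Hom(h_c(Y),h(Y))=CH^m(Y\times Y)_\Q,
\end{equation}
and the canonical map corresponds to the diagonal.

\subsection*{Weights}
We use the weight structure of Bondarko and H\'ebert \cite{Bo1,He}, and \emph{pure} means of weight $0$. Over a field the pure motives are the Chow motives, and $\Hom(M,N[1])=0$ for pure $M,N$. The functors $f^*,f_!$ preserve weights $\leq0$, and $f^!,f_*$ preserve weights $\geq0$. Smooth pullback, extension of the base field and external products preserve both conditions. If $M$ has weights $\leq0$ and $N$ has weights $\geq0$, then $\underline{\Hom}(M,N)$ has weights $\geq0$.

Let $Y$ be a variety over $\Omega$. By the decomposition theorem \cite{BBD}, the realization of a pure motive on $Y$ is a direct sum of shifted simple perverse sheaves. Pure motives generate $\DM(Y)$. Therefore:
\begin{itemize}
\item[$(*)$] every simple perverse constituent of the realization of a motive is, up to shift, a direct summand of the realization of a pure motive.
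\end{itemize}

\subsection*{Nearby cycles}
Let $\mathcal X$ be of finite type over the henselization, at a closed point, of a smooth curve over an algebraically closed field. Ayoub's functor $\Psi:\DM(\mathcal X_\eta)\to\DM(\mathcal X_s)$ has the following properties (\cite[Ch.~3]{Ay1}, \cite[\S10]{Ay2}).
\begin{itemize}
\item It receives a natural map from $i^*j_*$.
\item It commutes with proper direct images, smooth inverse images, finite base change and realization.
\item It is symmetric monoidal when $\mathcal X$ is the base.
\item If $\mathcal X$ is semistable and $D$ is a component of $\mathcal X_s$, then $\Psi(\one)|_D=v_*\one$, where $v$ is the inclusion in $D$ of the complement of the other components.
\end{itemize}
In particular, the stalk of $\Psi(\one)$ at a node $xy=\varepsilon$ is $h(\G_m)$. At a nondegenerate critical point in characteristic zero, a quadratic base change and a blow-up identify the stalk with the motive of a smooth affine quadric of the dimension of the fiber (compare \cite{AJ}).

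\subsection{Parity}
Let $\Lambda_a^n$ denote $\Lambda^n$ if $a$ is even and $\Sym^n$ if $a$ is odd.

\begin{defn}
A motive $M$ over a field has \emph{parity $a$} if $\Lambda_a^nM=0$ for some $n$. It is \emph{finite-dimensional} if it is the direct sum of a motive of parity $0$ and a motive of parity $1$.
\end{defn}

Parity can be tested after extending the field. It passes to sums, summands and duals, adds under tensor products, and is changed by a shift. The realization of a motive of parity $a$ lies in degrees congruent to $a$ modulo $2$. We also need two results of Kimura, valid in any rigid $\Q$-linear tensor category with $\operatorname{End}(\one)=\Q$ (\cite{Ki}, \cite[\S9]{AK}).
\begin{enumerate}
\item[(K1)] A morphism between motives of opposite parities is $\otimes$-nilpotent.
\item[(K2)] An endomorphism of a finite-dimensional motive with zero realization is nilpotent. In particular, a finite-dimensional motive with zero realization is zero.
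\end{enumerate}
The next lemma slightly extends a theorem of Guletskii \cite{Gu} and uses his filtration.

\begin{lem}\label{ext}
Let $A\to M\xrightarrow{v}C$ be a distinguished triangle in which $A$ has parity $a$. If $\Lambda_a^nv=0$ for some $n$, then $M$ has parity $a$. This applies if $C$ has parity $a$, or if $v$ is $\otimes$-nilpotent.
\end{lem}

\begin{proof}
The two-step filtration of $M$ induces multiplicative decreasing filtrations $F^\bullet$ on the motives $\Lambda_a^NM$, with $\operatorname{gr}^j=\Lambda_a^jA\otimes\Lambda_a^{N-j}C$. If $\Lambda^r_aA=0$, then $F^r=0$. As $F^1\Lambda_a^nM$ is the fiber of $\Lambda_a^nv=0$, the map $F^1\Lambda_a^nM\to\Lambda_a^nM$ is split surjective. Hence so is
\[(F^1\Lambda_a^nM)^{\otimes r}\to(\Lambda_a^nM)^{\otimes r}\to\Lambda_a^{nr}M.\]
This map factors through $F^r\Lambda_a^{nr}M=0$.
\end{proof}

\subsection{The use of the standard conjecture}

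\begin{conv}
Assumption \ref{B} is in force for the rest of the paper.
\end{conv}

It implies that homological and numerical equivalence agree over $\C$ \cite{Kl}, hence over $\Omega$. By Jannsen's theorem \cite{Ja}, homological motives over $\Omega$ then form a semisimple abelian category. The assumption is used only through the following lemma.

\begin{lem}\label{lift}
Let $\beta:A\to E$ be a morphism in $\DM(\Omega)$, with $A$ of weights $\geq0$ and $E$ pure. Let $c:\one\to E$ be a morphism whose class lies in the image of $H^0\rho(A)$. Then there is $u:\one\to A$ with $\rho(\beta u)=\rho(c)$.
\end{lem}

\begin{proof}
Choose a triangle $C\to A\to A'$ with $C$ pure and $A'$ of weights $\geq1$. Everything descends to a finitely generated field. As Galois modules, $H^0\rho(E)$ has weight $0$ and $H^0\rho(A')$ has weights $\geq1$. So $H^0\rho(C)$ and $H^0\rho(A)$ have the same image in $H^0\rho(E)$. By semisimplicity, $c$ lifts to $C$ modulo homological equivalence.
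\end{proof}

\section{The main theorems}

Let $\chi$ be the quadratic Kummer motive on $\G_m$, in characteristic different from $2$. We have $R\Gamma_c(\G_m,\chi)=0$. Let $S\subset\G_m$ be a nonempty finite set of rational points and put $U=\G_m\setminus S$. We also write $\chi$ for the pullback of $\chi$ by the product map $U^{(d)}\to\G_m$. For a sheaf or motive $\sigma$ on $U$, put
\[\sigma^{(d)}=(\operatorname{sym}_*\sigma^{\boxtimes d})^{S_d},\qquad \operatorname{sym}:U^d\to U^{(d)}.\]

\subsection{Hecke modifications}
Fix $n\geq1$ and set
\[N=nS,\qquad d_0=n(\deg N+1).\]
Let $\Bun$ be the stack of vector bundles of rank $n$ on $\PP^1$ trivialized along the divisor $N$. Let $\Mod^d$ classify injections $\varphi:\cE\to\cE'$ which respect the trivializations and whose cokernel has length $d$ and support in $U$. There are source and target maps $\mathsf s,\mathsf t:\Mod^d\to\Bun$, and a map $\pi=\operatorname{div}\det:\Mod^d\to U^{(d)}$. The maps $\mathsf s$ and $\mathsf t$ are smooth, and $(\pi,\mathsf t)$ is projective. Write $\Mod^d(\cE,\cE')$ for the fiber of $(\mathsf s,\mathsf t)$.

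\begin{lem}\label{vanish}
Let $d\geq d_0$. For all $\cE,\cE'$ over an algebraically closed field of characteristic different from $2$, we have $R\Gamma_c(\Mod^d(\cE,\cE'),\pi^*\chi)=0$.
\end{lem}

\begin{proof}
We may assume that the fiber is nonempty. The maps $\cE\to\cE'$ respecting the trivializations form an affine space. The fiber is the open subset where $\varphi_0$ and $\varphi_\infty$ are invertible, and $\pi^*\chi=\chi(\det\varphi_0/\det\varphi_\infty)$.

Write $\cE=\bigoplus\mathcal O(a_j)$ and $\cE'=\bigoplus\mathcal O(b_j)$, with both sequences nondecreasing. Since $\sum(b_j-a_j)=d$, some $i$ has $b_i-a_i\geq\deg N+1$. Put
\[\mathcal A=\bigoplus_{j>i}\mathcal O(a_j),\qquad\mathcal R=\bigoplus_{j\geq i}\mathcal O(b_j).\]
The vector space $\Hom(\cE/\mathcal A,\mathcal R(-N-\infty))$ acts on the affine space by translation, fixes $\varphi_\infty$, and surjects onto $H=\Hom(\cE_0/\mathcal A_0,\mathcal R_0)$. It suffices to prove the vanishing on each orbit. Thus we must show that $R\Gamma_c(\Phi,\chi(\det))=0$, where $\Phi$ is the set of invertible elements in a coset of $H$ in $\Hom(\cE_0,\cE'_0)$.

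The subspace $\psi^{-1}(\mathcal R_0)$ is independent of $\psi\in\Phi$, and its dimension is $n-i+1>\dim\mathcal A_0$. Choose a vector $v$ in it and a linear form $\lambda$ with $\lambda(\mathcal A_0)=0$ and $\lambda(v)=1$. Then
\[c\cdot\psi=\psi+(c-1)\lambda(\,\cdot\,)\psi(v)\]
defines an action of $\G_m$ on $\Phi$ which multiplies the determinant by $c$. Hence $\Phi\simeq\G_m\times\{\det=1\}$, and the K\"unneth formula concludes the proof.
\end{proof}

\subsection{An identity between Hecke operators}
In this subsection the base is $\F_q$, with $q$ odd. Let $\mathcal H$ be the tensor product of the spherical Hecke algebras of $GL_n$ at the closed points of $U$. It acts on functions on $\Bun(\F_q)$. For $D\in U^{(d)}(\F_q)$ it contains the operator
\[(T_Df)(\cE')=\sum_{\cE\subset\cE',\ \pi=D}f(\cE).\]
For a lisse sheaf $\tau$ on $U$, let $\tau(D)$ be the trace of Frobenius on the stalk of $\tau^{(d)}$ at $D$. Thus $\sum_D\tau(D)t^{\deg D}=L(U,\tau,t)$. Call a character of $\mathcal H$ \emph{automorphic} if it is the eigencharacter of a nonzero function on $\Bun(\F_q)$. The \emph{spread} of a bundle $\bigoplus\mathcal O(a_j)$ is $\max a_j-\min a_j$. We use four known facts.

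\begin{enumerate}
\item[(A1)] An element of $\mathcal H$ killed by all automorphic characters acts as zero. Indeed, $\mathcal H$ acts on $L^2(\Bun(\F_q))$ by commuting normal operators. The densities of the spectral measures of pairs of delta functions give eigenfunctions at almost all points of the spectrum.

\item[(A2)] For each automorphic character $\theta$ there is a lisse Weil sheaf $\tau$ of rank $n$ on $U$ with $\theta(T_D)=\tau(D)$ for all $D$. Indeed, $\theta$ occurs in a representation induced from cuspidal representations \cite{BJ}, and Lafforgue's theorem \cite{Laf} applies to these.

\item[(A3)] Let $\sigma$ be a tame, geometrically irreducible lisse sheaf of rank $n$ on $\PP^1\setminus S$. Then there is a nonzero cusp form $f$ on $\Bun(\F_q)$ with $T_Df=\sigma(D)f$ for all $D$. This is Lafforgue's theorem, with its compatibility at ramified places, together with \cite{JPSS}; the local conductors are at most $n$. The form $f$ is supported on bundles of spread at most $n\deg N$. For, if two consecutive degrees $a_j$ differ by at least $\deg N$, the value of $f$ equals a constant term.

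\item[(A4)] Let $\cL^e_{\sigma^\vee}$ be Laumon's sheaf on $\Mod^e$. It is the $S_e$-invariant part of the direct image of $(\sigma^\vee)^{\boxtimes e}$ from the stack of complete flags $\cE=\cE_0\subset\dots\subset\cE_e=\cE'$. Summation against its trace function is an element $\Av^e\in\mathcal H$. For $\theta$ and $\tau$ as in (A2),
\[\sum_e\theta(\Av^e)t^e=L(U,\sigma^\vee\otimes\tau,t).\]
See \cite{Lau}, \cite{FGKV} and the appendix of \cite{FGV}.
\end{enumerate}

The bounds in the next lemma do not depend on $q$.

\begin{lem}\label{hecke}
Let $\sigma$ be as in \textup{(A3)} and let $e>nd_0$.
\begin{enumerate}
\item For $D\in U^{(d)}(\F_q)$, we have $T_D\Av^e=q^{-d}\sigma(D)\Av^{e+d}$ on functions on $\Bun(\F_q)$.
\item The kernel function of $\Av^e$ is nonzero at some pair of bundles of spread at most $n\deg N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ and $\tau$ be as in (A2). By Lemma \ref{vanish} and the trace formula, $\sum_{\deg D=j}\chi(D)T_D$ acts as zero for $j\geq d_0$. So $L(U,\tau\otimes\chi,t)$ is a polynomial of degree less than $d_0$. The Grothendieck--Ogg--Shafarevich formula gives
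\[n|S|+\operatorname{Swan}(\tau)<d_0.\]
Since $\sigma$ is tame, the rational function $L(U,\sigma^\vee\otimes\tau,t)$ has degree less than $nd_0$.

If $\tau$ is not geometrically isomorphic to $\sigma$, this function is a polynomial. Then $\theta$ kills both sides of (1). Otherwise $\tau=\sigma\otimes c^{\deg}$, and the function is $P(ct)/(1-qct)$. Here $P$ is the reversed characteristic polynomial of Frobenius on $H^1_c(\sigma^\vee\otimes\sigma)$. Its degree is at most $nd_0$, so
\[\theta(\Av^e)=(qc)^eP(q^{-1}),\qquad\theta(T_D)=c^d\sigma(D).\]
Thus $\theta$ again takes the same value on both sides, and (1) follows from (A1).

The sheaf $\sigma^\vee\otimes\sigma$ is pure of weight $0$ by \cite{Laf}, so $P(q^{-1})\neq0$ by \cite{De}. Hence $\Av^e$ multiplies the form $f$ of (A3) by a nonzero scalar. This proves (2).
\end{proof}

\subsection{From functions to motives}
We now work over $\Omega$. Let $\cF$ be a direct summand of $f_*\one$, where $f$ is smooth and projective over $\PP^1\setminus S$. Suppose that $\rho(\cF)$ is concentrated in one degree $a$. The local system $\rho(\cF)[a]$ is semisimple by Deligne's theorem.

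\begin{defn}
A complex of sheaves $\mathcal M$ on $U^{(d)}$ is \emph{captured} if, after enlarging $\Omega$, there is a morphism $\alpha:\cG_1\to\cG_2$ in $\DM(U^{(d)})$ such that:
\begin{itemize}
\item $\cG_1$ has weights $\geq0$ and $\cG_2$ has weights $\leq0$;
\item $R\Gamma_c(U^{(d)},\cG_2\otimes\chi)=0$;
\item the identity of $\mathcal M$ is a finite sum of maps which factor through shifts of $\rho(\alpha)$.
\end{itemize}
\end{defn}

The class of captured complexes is stable under shifts, finite sums and direct summands.

\begin{prop}\label{capture}
Let $\sigma$ be an irreducible summand of $\rho(\cF)[a]$, of rank $n$. Then $\sigma^{(d)}$ is captured for all $d\geq d_0$.
\end{prop}

\begin{proof}
\underline{Step 1: the spaces.} Fix $e>nd_0$. Consider the two open substacks of $\Bun$ where the spread is at most $n\deg N$ and the degree lies in $[0,n)$, respectively in $[e+d,e+d+n)$. For $r\gg0$, let $B$ and $B'$ be the frame bundles of $H^0(\cE(r))$ over them. These are schemes of finite type, smooth over $\Bun$. Put $Y=\Mod^d\times_{\mathsf t,\Bun}B'$, and let $\mathfrak B\subset\Bun$ be the image of $Y$ under $\mathsf s$. It is a quasi-compact open substack, independent of $r$. We obtain maps
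\[B\times\mathfrak B\xleftarrow{\ \mathsf s\ }B\times Y\xrightarrow{\ g\ }U^{(d)}\times B\times B',\]
with $\mathsf s$ smooth and $g$ projective.

Take $r$ large for $\mathfrak B$ as well. For $M\gg0$, let $Q$ be the scheme classifying $\cE\in\mathfrak B$ together with an injection of $H^0(\cE(r))$ into the standard vector space of dimension $M$. The map $Q\to\mathfrak B$ is smooth with geometrically connected fibers. Put $Y_Q=Y\times_{\mathfrak B}Q$. The inclusion $H^0(\cE(r))\subset H^0(\cE'(r))$ and the frame of the latter space define a section $\iota$ of the smooth projection
\[\mathsf p:B\times Y_Q\to B\times Y.\]

\underline{Step 2: a perverse constituent.} Let $\cK_e$ be the direct image with compact supports of $\cL^e_{\sigma^\vee}$ under
\[B\times_{\Bun,\mathsf s}\Mod^e\to B\times\Bun,\]
and define $\cK_{e+d}$ likewise. All the data spread out over a regular finitely generated $\Z[1/2\ell]$-algebra $R\subset\Omega$. For $\sigma$ this may require a generically finite extension of $R$. One first fixes the isomorphism class of $\sigma$, and then lifts the resulting projective Galois representation, which is possible on an open subgroup. At each closed point of $\Spec R$ the sheaf $\sigma$ is tame and geometrically irreducible, by specialization of the tame fundamental group.

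Lemma \ref{hecke}(1) and the Chebotarev density theorem give an equality
\begin{equation}\label{K0}
[g_*\mathsf s^*\cK_e]=[\sigma^{(d)}(d)\boxtimes\cK_{e+d}|_{B\times B'}]
\end{equation}
in the Grothendieck group of constructible sheaves over $R$. By Lemma \ref{hecke}(2), the class of $\cK_{e+d}|_{B\times B'}$ is nonzero over every closed point of $\Spec R$; here we twist both bundles by a multiple of $\infty$ to normalize the degrees. So this class is nonzero over the fraction field of $R$.

Over that field the Grothendieck group is free on the simple perverse sheaves. The perverse sheaf $\sigma^{(d)}[d]$ is geometrically simple, so external product with it takes distinct simple objects to distinct simple objects. Therefore one such product occurs on the left of \eqref{K0}. Extending scalars to $\Omega$, we find a simple perverse constituent $\cK$ of $\cK_e|_{B\times\mathfrak B}$ and a simple perverse sheaf $\cK'$ on $B\times B'$ such that
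\begin{equation}\label{const}
\sigma^{(d)}[d]\boxtimes\cK'\ \text{ is a perverse constituent of }\ g_*\mathsf s^*\cK.
\end{equation}

\underline{Step 3: the motives.} The pullback of $\cK_e$ to $B\times Q$ is a direct summand of the realization of a motive, since $\sigma^\vee$ is. The pullback of $\cK$ is a shift of one of its simple constituents. By $(*)$ it is a shifted summand of $\rho(\cW)$, for some pure motive $\cW$ on $B\times Q$. The pullback $\widetilde\cW$ of $\cW$ to $B\times Y_Q$ is pure, because $\mathsf s$ is smooth. Its realization contains a shift of $\mathsf p^!\mathsf s^*\cK$ as a direct summand. Consider the counit
\[\widetilde\alpha:\ \widetilde\cG_1=g_*\iota^!\widetilde\cW=g_!\mathsf p_!\iota_!\iota^!\widetilde\cW\longrightarrow g_!\mathsf p_!\widetilde\cW=\widetilde\cG_2.\]
Its source has weights $\geq0$ and its target has weights $\leq0$. The composite
\[\mathsf s^*\cK=\mathsf p_!\iota_!\iota^!\mathsf p^!\mathsf s^*\cK\to\mathsf p_!\mathsf p^!\mathsf s^*\cK\to\mathsf s^*\cK\]
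is the identity. So the identity of $g_*\mathsf s^*\cK$ factors through a shift of $\rho(\widetilde\alpha)$.

The complex $\mathsf s^*\cK$ is semisimple, as $\mathsf s$ is smooth, and it is a shifted summand of $\rho(\iota^!\widetilde\cW)$. By $(*)$ and the decomposition theorem, $g_*\mathsf s^*\cK$ is semisimple. Thus the constituent in \eqref{const} is a shifted direct summand. It follows that the identity of $\sigma^{(d)}\boxtimes\cK'$ factors through a shift of $\rho(\widetilde\alpha)$.

The fibers of $B\times Y_Q\to B\times Q\times B'$ are the varieties $\Mod^d(\cE,\cE')$, and $\widetilde\cW$ is pulled back from the target. By Lemma \ref{vanish} and the projection formula, the direct image with compact supports of $\widetilde\cG_2\otimes\chi$ to $B\times B'$ is zero.

\underline{Step 4: passage to a fiber.} Let $\Sigma$ be a smooth dense open subset of the support of $\cK'$ on which $\cK'$ is lisse. Let $i$ be the inclusion of $U^{(d)}\times\Sigma$. The canonical map $i^!\to i^*$ is an isomorphism on $\sigma^{(d)}\boxtimes\cK'$. Let $\alpha$ be the fiber of
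\[i^!\widetilde\cG_1\to i^*\widetilde\cG_1\to i^*\widetilde\cG_2\]
over a geometric generic point of $\Sigma$. The weight conditions are preserved, and the vanishing follows by base change. So $\alpha$ captures a nonzero sum of copies of $\sigma^{(d)}$.
\end{proof}

\begin{thm}\label{curve}
If the geometric generic fiber of $\cF$ has parity $a$, then $R\Gamma_c(U,\cF\otimes\chi)$ has parity $a+1$.
\end{thm}

\begin{proof}
By specialization of cycles, all geometric fibers of $\cF$ have parity $a$. Put $\cL=(\cF[a])^{(D)}$ for an integer $D\gg0$. It is a shift of a pure motive, its geometric stalks have parity $0$, and
\[R\Gamma_c(U^{(D)},\cL\otimes\chi)=\Sym^D\big(R\Gamma_c(U,\cF\otimes\chi)[a]\big).\]
We have to show that this motive is zero.

Write $\rho(\cF)[a]=\sigma_1\oplus\dots\oplus\sigma_r$ with the $\sigma_j$ irreducible. Then $\rho(\cL)$ is the sum of the sheaves
\[\operatorname{add}_*\big(\sigma_1^{(d_1)}\boxtimes\dots\boxtimes\sigma_r^{(d_r)}\big),\qquad d_1+\dots+d_r=D,\]
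where $\operatorname{add}$ is the addition of divisors. In each term some $d_j$ is large. By Proposition \ref{capture}, $\sigma_j^{(d_j)}$ is captured by a morphism $\alpha_j$. The whole term is then captured by $\operatorname{add}_*(\alpha_j\boxtimes\operatorname{sym}_*\cF^{\boxtimes(D-d_j)})$, because $\operatorname{add}$ is finite and $\operatorname{add}^*\chi=\chi\boxtimes\chi$. So $\rho(\cL)$ is captured, say by $\alpha:\cG_1\to\cG_2$.

Consider the following motives over $\Omega$:
\[A_1=R\Gamma(U^{(D)},\underline{\Hom}(\cL,\cG_1)),\qquad A_2=R\Gamma(U^{(D)},\underline{\Hom}(\cG_2,\cL)).\]
Their tensor product has weights $\geq0$. Choose a reduced divisor $t\in U^{(D)}(\Omega)$. Composition through $\alpha$, followed by restriction to $t$, is a morphism
\[\beta:A_1\otimes A_2\to\cL_t^\vee\otimes\cL_t\]
with pure target. Since $\rho(\cL)$ is captured, the class of the identity lies in the image of $H^0\rho(\beta)$. Lemma \ref{lift} gives $u:\one\to A_1\otimes A_2$ such that the composite
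\[\gamma:\cL\xrightarrow{u}\cL\otimes A_1\otimes A_2\to\cG_1\otimes A_2\xrightarrow{\alpha}\cG_2\otimes A_2\to\cL\]
satisfies $\rho(\gamma)_t=\operatorname{id}$.

The sheaf $\rho(\cL)$ is lisse on the connected open set of reduced divisors, and it has no sections supported on the complement. Hence $\rho(\gamma)=\operatorname{id}$. By (K2), $\gamma$ is an isomorphism at every geometric point, so it is an isomorphism. Thus $\cL$ is a direct summand of $\cG_2\otimes A_2$. Finally,
\[R\Gamma_c(U^{(D)},\cG_2\otimes A_2\otimes\chi)=R\Gamma_c(U^{(D)},\cG_2\otimes\chi)\otimes A_2=0.\qedhere\]
\end{proof}

\subsection{Higher dimensions}
Let $X$ be a smooth closed subvariety of a projective space over $\Omega$, of pure dimension $m$. Enlarge $\Omega$ and choose quadratic forms $s_1,s_1',\dots,s_m,s_m'$ which are generic over a field of definition of $X$. They cut out a normal crossings divisor $\Delta$ on $X$. Put
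\[A(X)=R\Gamma_c\Big(X\setminus\Delta,\ \chi\big(\textstyle\prod_is_i/s_i'\big)\Big).\]
Extracting square roots of all $2m$ forms gives a smooth cover of $X$ with group $(\Z/2)^{2m}$. The motive $A(X)$ is the part of the motive of this cover on which each generator acts by $-1$. So it is a Chow motive, self-dual up to a twist. Since $X\setminus\Delta$ is affine, its realization is concentrated in degree $m$.

\begin{prop}\label{twist}
The motive $A(X)$ has parity $m$.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Let $Y\to X$ be the cover obtained from the first $2m-2$ forms. Let $f:\widetilde Y\to\PP^1$ be the fibration given by $s_m/s_m'$, after blowing up the smooth base locus.

The map $f$ is smooth over $0$ and $\infty$, and its critical points are nondegenerate. To see the latter, let $x_i$, for $i\in I$, be local equations of the branch divisors through the image in $X$ of a critical point. This image is a critical point of the pencil on the stratum $\{x_i=0,\ i\in I\}$. By genericity it is nondegenerate there, and it is not critical on any larger stratum. So each $\partial f/\partial x_i$ is nonzero at the point. Substituting $x_i=u_i^2$ gives a nondegenerate Hessian on $Y$.

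Let $\cG$ be the part of $f_*\one$ on which the generators act by $-1$. Let $S\subset\G_m$ be a nonempty finite set containing the critical values, and let $\cF$ be the restriction of $\cG$ to $\PP^1\setminus S$. The exceptional divisor contributes nothing to $\chi$-twisted cohomology, so
\[A(X)=R\Gamma_c(\G_m,\cG\otimes\chi).\]
The geometric generic fiber of $\cF$ is $A(X_t)$, where $X_t$ is the generic member of the pencil. By induction and Theorem \ref{curve}, $R\Gamma_c(U,\cF\otimes\chi)$ has parity $m$. By duality so does $R\Gamma(U,\cF\otimes\chi)$.

It remains to account for the singular fibers. For $s\in S$, consider the triangle $\cG_s\to\Psi_s\to\Phi_s$ of nearby and vanishing cycles of $\cG$. The motive $\Psi_s$ has parity $m-1$, because $\Psi$ is monoidal. So does $\Phi_s$: it is a summand of a sum of reduced motives of affine quadrics, each of which is a shifted Tate motive with realization in degree $m-1$. The map
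\[v:A(X)\to\bigoplus_s\cG_s\to\bigoplus_s\Psi_s\]
factors through $R\Gamma(U,\cF\otimes\chi)$, so it is $\otimes$-nilpotent by (K1). Its fiber is an extension of $\bigoplus_s\Phi_s[-1]$ by $R\Gamma_c(U,\cF\otimes\chi)$, and both have parity $m$. Two applications of Lemma \ref{ext} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
The statement is insensitive to extension of the base field. Suppose first that $V$ is defined over $\Omega$, and that $m=\dim V\geq1$. Resolve the projective closure of $V$ by blowing up centers at infinity. The boundary of the resolution $X$ is then the support of an effective ample divisor. So we can embed $X$ in a projective space in such a way that $V=X\setminus\{l=0\}$ for a linear form $l$.

Over the affine space of tuples $(s_i,s'_i)$, consider the smooth family of varieties
\[V_{s,s'}=\Big\{(x,y):\ x\in X,\ \textstyle\prod_is_i(x)s_i'(x)\neq0,\ y^2=\prod_is_i(x)/s_i'(x)\Big\},\]
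with the involution $\epsilon:y\mapsto-y$. By Proposition \ref{twist} and \eqref{hom}, the cycle $\delta_n(V_{s,s'})\circ(1-\epsilon)^{\otimes n}$ vanishes on the generic fiber for some $n$. By specialization \cite[\S20.3]{Fu} it vanishes on every fiber. Take $s_i=s_i'=l^2$ for all $i$. Then $V_{s,s'}=V\times\{\pm1\}$. Restricting to the component where all the coordinates $y$ equal $1$ gives $\delta_n(V)=0$.

Now let $V$ be defined over an algebraically closed field $k$ of characteristic $p$. It lifts to a smooth affine scheme over the Witt ring $W(k)$ by \cite[Th\'eor\`eme~6]{El}. The relation holds on the generic fiber, and it specializes to $V$.
\end{proof}

\subsection{Varieties over a finite field}
Let $X$ be smooth, projective and geometrically connected over $\F_q$, of dimension $m\geq2$. Let $\widetilde X\to\PP^1$ be the fibration of a Lefschetz pencil, and let $i:F\to\widetilde X$ be a smooth fiber defined over $\F_q$. The normal bundle of $F$ is trivial and $H^1(F,\Q(1))=0$. Therefore the Gysin map $i_*\one(-1)[-2]\to\one$ lifts uniquely to the extension by zero of $\one$ from $\widetilde X\setminus F$. This defines a motive $E$ and triangles
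\begin{equation}\label{tri}
h(F)(-1)[-2]\to h_c(\widetilde X\setminus F)\to E,\qquad h_c(\widetilde X\setminus F)\to h(\widetilde X)\to h(F).
\end{equation}

\begin{prop}\label{monad}
The motive $E$ has parity $m$, and its realization is concentrated in degree $m$.
\end{prop}

\begin{proof}
We may work over $\overline\F_q$ and assume that $F$ lies over $0$. Let $\mathcal C$ be the conic $xy=\varepsilon z^2$ over the henselization of the $\varepsilon$-line at $0$. It is a double cover of $\PP^1$ by $(x+y)/z$, with involution $x\leftrightarrow y$. This holds in every characteristic. Put $\mathcal Z=\widetilde X\times_{\PP^1}\mathcal C$. Its generic fiber $Z$ is smooth and projective. Its special fiber $Z_0$ consists of two copies of $\widetilde X$ glued along $F$. A superscript $-$ will denote the anti-invariant part.

Let $V\subset Z$ be the complement of the fibers over the ramification points and of the preimage of the exceptional divisor. It is finite over the complement of an ample divisor in $X$, so it is affine. The involution acts trivially on the motive of a smooth conic and on its ramification points. Hence $h(Z\setminus V)^-=0$, and by localization and duality
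\[h_c(V)^-\simeq h(Z)^-\simeq h(V)^-.\]
By \eqref{hom}, Theorem \ref{affine} says that some $\Lambda_m^n$ kills the map $h_c(V)\to h(V)$. So $h(Z)^-$ has parity $m$. Its realization lies in degree $m$ because $V$ is affine. Both properties pass to $\Psi(h(Z)^-)$.

It remains to identify this motive with $E$. The scheme $\mathcal Z$ is smooth over $\mathcal C$ along $F$, and smooth over the base elsewhere. So the cone of $\one\to\Psi(\one)$ on $Z_0$ is $i_*\one(-1)[-1]$. The involution acts on it by $-1$, and $h(Z_0)^-=h_c(\widetilde X\setminus F)$. We obtain a triangle
\[h(F)(-1)[-2]\to h_c(\widetilde X\setminus F)\to\Psi(h(Z)^-).\]
Its first map comes from a morphism of motives on $\widetilde X$. By purity that morphism is a rational multiple of the lifted Gysin map. The multiple can be computed for the family $\mathcal C$ itself, and it is nonzero because the anti-invariant part of the generic conic vanishes. Hence $\Psi(h(Z)^-)\simeq E$.
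\end{proof}

Put $H_{\rm van}(F)=H^{m-1}(F)/H^{m-1}(X)$, in geometric $\ell$-adic cohomology. By Proposition \ref{monad}, the triangles \eqref{tri} and duality, every eigenvalue of Frobenius on $\rho(E)$ either has weight $m$ or occurs in $H_{\rm van}(F)\oplus H_{\rm van}(F)(-1)$.

Deligne's gcd theorem (\cite[Th\'eor\`eme~4.5.1]{De}, see also \cite{KM}) has the following consequence, for a Lefschetz pencil of sufficiently high degree. For any algebraic number $\mu$, there is a smooth member $F$ over some $\F_{q^r}$ such that $\mu^r$ is not an eigenvalue on $H_{\rm van}(F)$. At most one of $\lambda$ and $\lambda/q$ has weight $m-1$, so we obtain:
\begin{itemize}
\item[$(**)$] if $\lambda$ is not a Weil number of weight $m$, there is a smooth member over some $\F_{q^r}$ for which $\lambda^r$ is not an eigenvalue on $\rho(E)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
We use induction on the dimension, the case of curves being known \cite{Ki}. We may extend $\F_q$ and take the variety to be $X$ as above. Let $\phi$ denote the Frobenius endomorphism of a Chow motive. It commutes with all morphisms $M\to N[j]$ between Chow motives, because Frobenius acts by $q^w$ on motivic cohomology of weight $w$ \cite{So,Ge}. By (K2), $\phi$ satisfies a polynomial equation on every finite-dimensional Chow motive.

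We first show that it satisfies one on $h(X)$. Apply Theorem \ref{affine} to $X\setminus F$. By localization, $\delta_n(X)$ is a sum of correspondences of two kinds. Those of the first kind factor through $h(X)\to h(F)$ in one factor of the source. Those of the second kind factor through $h(F)(-1)[-2]\to h(X)$ in one factor of the target. Choose a nonconstant polynomial $R$ such that $R(\phi)$ kills $h(F)$ and $h(F)(-1)[-2]$. Then
\[R(\phi)^{\otimes n}\circ\delta_n(X)\circ R(\phi)^{\otimes n}=0,\]
that is, $\Lambda_m^n(R(\phi)^2)=0$. Taking the trace over $n-1$ factors gives a monic polynomial equation for $R(\phi)^2$, as required.

Thus $h(X)$, $h(\widetilde X)$, $h(F)$ and $h(F)(-1)[-2]$ split into primary parts $M_P$ for $\phi$, indexed by irreducible polynomials $P$. There are no morphisms of any degree between parts with different $P$. So the triangles \eqref{tri} split accordingly. Let $\lambda$ be a root of $P$.

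Suppose that $\lambda$ is a Weil number of weight $m$. The motives $h(F)_P$ and $(h(F)(-1)[-2])_P$ are finite-dimensional with realization in degree $m$, so they have parity $m$. So does $E_P$. By Lemma \ref{ext}, $h(\widetilde X)_P$ has parity $m$, and so has its summand $h(X)_P$.

Otherwise choose $F$ as in $(**)$. Replace $q$ by $q^r$ and $P$ by the minimal polynomial of $\lambda^r$; this can only enlarge $h(X)_P$. Now $E_P$ has parity $m$ and zero realization, so $E_P=0$ by (K2). We get a triangle of Chow motives
\begin{equation}\label{split}
(h(F)(-1)[-2])_P\xrightarrow{i_*}h(\widetilde X)_P\xrightarrow{i^*}h(F)_P,
\end{equation}
which splits by weights. Hence $h(X)_P$ is finite-dimensional in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
The case of curves is clear. Let $X$ have dimension $m\geq2$ and let $L$ be an ample class. We prove by induction on $m$ that
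\begin{equation}\label{HL}
CH_1(X)_\Q=L^{m-2}\cdot\Pic(X)_\Q.
\end{equation}
This is trivial for $m=2$, so let $m\geq3$. By taking norms we may extend $\F_q$. Neither $q$ nor $q^{m-1}$ has weight $m$. They can be eigenvalues on $\rho(E)$ only if $m=3$ and $q$ occurs on $H_{\rm van}(F)$. Choose a smooth member $F$ of a pencil in a multiple of $L$ which avoids this.

Then \eqref{split} applies to $P=t-q^j$ for $j=1$ and $j=m-1$. Cycles of codimension $j$ are carried by this primary part. We obtain exact sequences
\[0\to CH^{j-1}(F)_\Q\to CH^j(\widetilde X)_\Q\to CH^j(F)_\Q\to0,\qquad j=1,\ m-1.\]
For $j=1$ this shows that $\Pic(X)_\Q\to\Pic(F)_\Q$ is surjective, since the exceptional divisor restricts to a multiple of $L$. For $j=m-1$ the last term is $CH_0(F)_\Q=\Q$. It is spanned by the restriction of a curve contracted in $X$. So $CH_1(F)_\Q\to CH_1(X)_\Q$ is surjective. Now \eqref{HL} for $F$ implies \eqref{HL} for $X$.

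If $L^{m-2}\cdot D$ is numerically trivial, then so is $D$, by the Hodge index theorem. A numerically trivial divisor class over a finite field is torsion.
\end{proof}

\section{Applications over global fields}

\subsection*{The Albanese kernel}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $K=\F_q(C)$ with $C$ a smooth projective curve, and let $d=\dim X$. Extend $X$ to a smooth projective family $f:\mathcal X\to C^\circ$ over an affine open subset of $C$. Let $z\in T(X)$, and let $\bar z$ be the closure in $\mathcal X$ of a representing cycle.

The class of $\bar z$ in the geometric cohomology group $H^{2d}(\mathcal X,\Q_\ell(d))$ is zero. Indeed, since $C^\circ$ is affine, the Leray filtration has only the two pieces
\[H^0(C^\circ,R^{2d}f_*\Q_\ell(d))\quad\text{and}\quad H^1(C^\circ,R^{2d-1}f_*\Q_\ell(d)).\]
The component in the first is the degree of $z$. The component in the second is the Kummer class of the image of $z$ in $\Alb_X(K)$.

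By de Jong's theorem \cite{dJ}, there is a smooth projective variety $Y$ with a map to $C$ whose restriction $Y^\circ$ to $C^\circ$ is an alteration of $\mathcal X$. Pull $\bar z$ back to $Y^\circ$ and extend it to a one-cycle $y$ on $Y$. The class of $y$ comes from the homology of the projective scheme $Y'=Y\setminus Y^\circ$.

Let $D\in\Pic(Y)$ have degree zero on every curve in $Y'$. Then a multiple of $D|_{Y'}$ is algebraically trivial, so its Chern class vanishes, and $y\cdot D=0$. By linear algebra, $y$ is numerically equivalent to a rational combination of curves in $Y'$. By Theorem \ref{main2}(2) the two are equal in $CH_1(Y)_\Q$. So $y$ vanishes in $CH_1(Y^\circ)_\Q$. Pushing forward to $\mathcal X$ shows that $z$ is torsion.

Now let $X$ be a surface. By resolution of threefolds \cite{CP}, it is the generic fiber of a map $Y\to C$ with $Y$ a smooth projective threefold. By Theorem \ref{main2}(2), the group $CH^2(Y)$ modulo torsion embeds in $\Hom(\operatorname{NS}(Y),\Z)$. Its torsion subgroup is finite, including the $p$-primary part, by \cite[Th\'eor\`eme~1]{CTSS}. So $CH^2(Y)$ is finitely generated, and so is its quotient $CH_0(X)$. The torsion subgroup $T(X)$ is therefore finite.
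\end{proof}

\subsection*{Higher $K$-groups}

\begin{proof}[Proof of Corollary \ref{Kcor}]
We follow Soul\'e and Geisser \cite{So,Ge}. Let $Y$ be smooth, projective and geometrically connected of dimension $m$ over $\F_q$. Its motivic cohomology of weight $j$ is carried by $h(Y)_{t-q^j}$. By Theorem \ref{main2}(1), (K2) and the Weil conjectures, this motive is zero for $j>m$ and equals $\one(-m)[-2m]$ for $j=m$. Hence
\[H^i(Y,\Q(j))=0\qquad\text{for }j\geq m\text{ and }(i,j)\neq(2m,m).\]
In weights $j=0,1$ the vanishing for $i\neq2j$ is classical. For $m=2$ this covers all weights and proves (1).

For (2), we show by induction on $m$ that $H^*(L,\Q(j))=0$ for $j>m$. We may assume that $L$ is finitely generated. By \cite{dJ} and a transfer argument, we may assume that it is the function field of a variety $Y$ as above. In the coniveau spectral sequence, a point $x$ of codimension $c>0$ contributes $H^*(\kappa(x),\Q(j-c))$, which vanishes by induction. So $H^*(L,\Q(j))=H^*(Y,\Q(j))=0$. In degree $j$ this group is $K_j^M(L)\otimes\Q$.
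\end{proof}

\begin{thebibliography}{FGKV}

\bibitem[An]{An} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[AK]{AK} Y. Andr\'e and B. Kahn, \emph{Nilpotence, radicaux et structures mono\"{\i}dales}, Rend. Sem. Mat. Univ. Padova 108 (2002).

\bibitem[Ay1]{Ay1} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique II}, Ast\'erisque 315 (2007).

\bibitem[Ay2]{Ay2} J. Ayoub, \emph{La r\'ealisation \'etale et les op\'erations de Grothendieck}, Ann. Sci. \'ENS 47 (2014).

\bibitem[Ay3]{Ay3} J. Ayoub, \emph{The motivic vanishing cycles and the conservation conjecture}, in Algebraic cycles and motives I, LMS Lecture Notes 343 (2007).

\bibitem[AJ]{AJ} R. Azouri and E. Jacobsen, \emph{The motivic Picard--Lefschetz formula}, arXiv:2510.12762.

\bibitem[Bei]{Bei} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).

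\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bo1]{Bo1} M. Bondarko, \emph{Weights for relative motives: relation with mixed complexes of sheaves}, IMRN (2014).

\bibitem[Bo2]{Bo2} M. Bondarko, \emph{Conservativity of realizations implies that numerical motives are Kimura-finite and motivic zeta functions are rational}, arXiv:1807.10791.

\bibitem[BJ]{BJ} A. Borel and H. Jacquet, \emph{Automorphic forms and automorphic representations}, with a supplement by R. P. Langlands, Proc. Sympos. Pure Math. 33, Part 1 (1979).

\bibitem[CD]{CD} D.-C. Cisinski and F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CTSS]{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and C. Soul\'e, \emph{Torsion dans le groupe de Chow de codimension deux}, Duke Math. J. 50 (1983).

\bibitem[CP]{CP} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).

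\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[El]{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'ENS 6 (1973).

\bibitem[FGKV]{FGKV} E. Frenkel, D. Gaitsgory, D. Kazhdan and K. Vilonen, \emph{Geometric realization of Whittaker functions and the Langlands conjecture}, J. Amer. Math. Soc. 11 (1998).

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GL]{GL} E. Gazaki and I. Leal, \emph{Zero-cycles on a product of elliptic curves over a $p$-adic field}, arXiv:1802.03823.

\bibitem[Ge]{Ge} T. Geisser, \emph{Tate's conjecture, algebraic cycles and rational $K$-theory in characteristic $p$}, $K$-Theory 13 (1998).

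\bibitem[Gu]{Gu} V. Guletskii, \emph{Finite-dimensional objects in distinguished triangles}, J. Number Theory 119 (2006).

\bibitem[He]{He} D. H\'ebert, \emph{Structure de poids \`a la Bondarko sur les motifs de Beilinson}, Compos. Math. 147 (2011).

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).

\bibitem[Ja]{Ja} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).

\bibitem[Ka]{Ka} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'ENS 36 (2003).

\bibitem[KM]{KM} N. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Ki]{Ki} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).

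\bibitem[Kl]{Kl} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Lau]{Lau} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[Mi]{Mi} J. S. Milne, \emph{Lefschetz motives and the Tate conjecture}, Compositio Math. 117 (1999).

\bibitem[RS]{RS} W. Raskind and M. Spiess, \emph{Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields}, Compositio Math. 121 (2000).

\bibitem[So]{So} C. Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).

\end{thebibliography}

\end{document}
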